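# Schmidt's conjecture on normality with respect to matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S,T$ be ergodic endomorphisms of the $d$-torus with no common positive power. We prove that the points which equidistribute under $S$ and have non-dense orbit under $T$ form a set of full Hausdorff dimension. No commutativity, hyperbolicity or irreducibility is assumed. This proves a 1964 conjecture of W. M. Schmidt in every dimension and answers a question of Einsiedler and Maier. We also determine exactly which families of matrices occur as the family for which some vector is normal, and we confirm a conjecture of Bergelson, Einsiedler and Tseng on several commuting maps.

## 1. Introduction

Fix $d\ge1$. Let $\mathcal E$ be the set of invertible rational $d\times d$ matrices whose eigenvalues are algebraic integers and are not roots of unity. These are Schmidt's *almost integer ergodic* matrices. The integer matrices in $\mathcal E$ are the ergodic endomorphisms of $\mathbb R^d/\mathbb Z^d$. Points will be column vectors and frequencies will be row vectors. For $T\in\mathcal E$ put

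$$\mathrm{Eq}(T)=\{x\in\mathbb R^d:(T^nx)_{n\ge0}\text{ is uniformly distributed mod }\mathbb Z^d\},$$

$$\mathrm{ND}(T)=\{x\in\mathbb R^d:\inf_{n\ge0}\operatorname{dist}(T^nx,\mathbb Z^d)>0\}.$$

Points of $\mathrm{Eq}(T)$ are called *$T$-normal*. Points of $\mathrm{ND}(T)$ have non-dense orbit, so they are not $T$-normal. Write $S\sim T$ if $S^p=T^q$ for some $p,q\ge1$. A set is *thick* if it has Hausdorff dimension $d$ in every ball.

### Previous results

Schmidt [S2] showed that $S\sim T$ implies $\mathrm{Eq}(S)=\mathrm{Eq}(T)$. He proved the converse for commuting matrices under an expansion hypothesis, and conjectured it in general. Brown and Moran [BM] proved the conjecture for commuting matrices. Brown, Moran and Pollington [BMP] proved it for $d=2$. To my knowledge it has remained open for every $d\ge3$.

A stronger problem asks for points that are normal for $S$ and have non-dense orbit under $T$.

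* Bergelson, Einsiedler and Tseng [BET] obtained full dimension for the set of points with *dense* $S$-orbit and non-dense $T$-orbit. They assume that $S,T$ are commuting automorphisms without rank-one factors and that $T$ is hyperbolic. They conjectured an extension to two maps of each kind.
* Lytle and Maier [LM] obtained full dimension, with $S$-normality, when the weak stable subspaces of $S$ and $T$ are complementary.
* Einsiedler and Maier [EM] did so for totally irreducible automorphisms with different weak stable subspaces. They conjectured that the set is dense unless $S$ and $T$ satisfy "strong coincidences". They also gave a pair in dimension four beyond their method and asked whether the set has full dimension there.

Host-type equidistribution theorems give further cases. For non-commuting maps, Hochman's version assumes total irreducibility and multiplicative independence of the eigenvalues; see [H, §1.4].

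### New results

**Theorem A.** *For $S,T\in\mathcal E$ the following are equivalent:*

1. *$S\not\sim T$;*
2. *$\mathrm{Eq}(S)\not\subset\mathrm{Eq}(T)$;*
3. *$\mathrm{Eq}(S)\cap\mathrm{ND}(T)$ is thick.*

This proves Schmidt's conjecture. It also shows that $S\sim T$ is the only obstruction in the problem of Einsiedler and Maier.

To treat families, define

$$\mathcal C(S,T)=\{\alpha\in\mathbb Q^d:\text{ for some }p,q\ge1,\ \ \alpha S^{pn}=\alpha T^{qn}\text{ for all }n\ge0\}.$$

Say that $T\in\mathcal E$ is *free from* $\mathcal S\subset\mathcal E$ if some nonzero $\alpha\in\mathbb Q^d$ lies in none of the sets $\mathcal C(S,T)$ with $S\in\mathcal S$. Put $\mathrm{Eq}(\mathcal S)=\bigcap_{S\in\mathcal S}\mathrm{Eq}(S)$.

**Theorem B.** *Let $\mathcal S\subset\mathcal E$ be arbitrary.*

1. *If $T$ is not free from $\mathcal S$, then $\mathrm{Eq}(\mathcal S)\subset\mathrm{Eq}(T)$.*
2. *If $T$ is free from $\mathcal S$, then $\mathrm{Eq}(\mathcal S)\cap\mathrm{ND}(T)$ is thick.*
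3. *The set of $x\in\mathrm{Eq}(\mathcal S)$ that are normal for no matrix free from $\mathcal S$ is thick.*

*Consequently, some vector is normal for exactly the matrices in $\mathcal S$ if and only if every $T\in\mathcal E\setminus\mathcal S$ is free from $\mathcal S$.*

For $d=1$ this classification is due to Schmidt [S1], and its dimension statement to Pollington [P]. There the only requirement is that $\mathcal S$ be closed under $\sim$.

For $d\ge2$ there are further constraints. Every nonzero $\alpha$ is an eigenvector, with eigenvalue $2$, of some $S\not\sim2I$. So a vector that is normal for all $S\not\sim2I$ is also normal for $2I$.

Finally, call $S,T\in\mathcal E$ *independent* if one of the following holds:

* $ST=TS$, and no $S^pT^q$ with $(p,q)\in\mathbb Z^2\setminus\{0\}$ has eigenvalue $1$;
* every eigenvalue of $S$ is multiplicatively independent of every eigenvalue of $T$.

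**Theorem C.** *Let $T_1,\dots,T_J\in\mathcal E$, and let $\mathcal S$ be the set of matrices in $\mathcal E$ independent of each $T_j$. Then $\mathrm{Eq}(\mathcal S)\cap\mathrm{ND}(T_1)\cap\dots\cap\mathrm{ND}(T_J)$ is thick.*

Commuting pairs without rank-one factors are independent. Thus Theorem C proves the conjecture in [BET, §1], reading "general position" as their hypothesis of no rank-one factors, and with equidistribution in place of density. Two-sided orbits of automorphisms are covered by adding the $T_j^{-1}$ to the list.

### Method

The plan comes from the classification of simple normality by Becher, Bugeaud and Slaman [BBS]. They build a Cantor set that is biased in one base but *exactly balanced* in the related bases that must be preserved. The balance comes from the product $\prod_m(1-q^m)$, which vanishes as soon as one factor does. They handle unrelated bases by Fourier analysis, and then alternate between such Cantor sets.

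Matrices need the same kind of balance. If $S=\operatorname{diag}(2,3)$ and $T=\operatorname{diag}(2,9)$, then the hole in the $T$-orbit must be invisible in each coordinate separately. In §3 we achieve this by sharing each constraint among several directions. The product in (3.2) plays the role of $\prod(1-q^m)$.

Large Fourier coefficients of the resulting measure occur only at frequencies with few "digits in base $T$". In §4 we show that an $S$-orbit rarely meets such frequencies. That step is in the spirit of Senge and Straus [SeS] and of the Riesz product method of [BM, BMP].

## 2. Preliminaries

Write $e(t)=e^{2\pi it}$, $\|t\|=\operatorname{dist}(t,\mathbb Z)$ and $\hat\nu(\gamma)=\int e(\gamma x)\,d\nu(x)$. Norms of vectors are Euclidean.

Let $T\in\mathcal E$ and $0\ne\alpha\in\mathbb Q^d$. By Cayley–Hamilton, the powers $T^n$, $n\ge0$, have a common denominator. By Kronecker's theorem, each irreducible rational factor of the characteristic polynomial has a root of modulus greater than $1$. The Jordan form then gives $|\alpha T^n|\asymp(n+1)^bR^n$ for some $b\ge0$ and $R>1$. Hence

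$$|\alpha T^{n+k}|\gg R^k|\alpha T^n|\qquad(n,k\ge0).\tag{2.1}$$

A matrix is *non-degenerate* if no quotient of two distinct eigenvalues is a root of unity. Every sufficiently divisible power of $T$ is non-degenerate.

Let $\Theta\in\mathcal E$ be non-degenerate, and let $F=\prod_\lambda(X-\lambda)^{e_\lambda}$ be the monic polynomial of least degree with $\alpha F(\Theta)=0$. We identify

$$V=\alpha\,\mathbb Q[\Theta]\quad\text{with}\quad A=\mathbb Q[X]/(F)$$

by $\alpha P(\Theta)\leftrightarrow P(\theta)$, where $\theta$ is the class of $X$. For $q\ge1$,

$$\text{the minimal polynomial of }\theta^q\text{ is }F_q=\prod_\lambda(X-\lambda^q)^{e_\lambda}.\tag{2.2}$$

Indeed, the $\lambda^q$ are distinct, and for any polynomial $G$ the order of $G(X^q)$ at $\lambda$ equals the order of $G$ at $\lambda^q$. In particular, $\alpha\,\mathbb Q[\Theta^q]=V$.

**Lemma 1** (cf. [S2]). *Let $S\in\mathcal E$, $x\in\mathrm{Eq}(S)$ and $0\ne\beta\in\mathbb Q^d$. Then $e(\beta S^nx)$ has mean zero along every arithmetic progression. Moreover, $\mathrm{Eq}(S)=\mathrm{Eq}(S^p)$ for all $p\ge1$.*

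*Proof.* Modulo $\mathbb Z^d$, the vectors $\beta S^n$ take finitely many values and satisfy a monic integer recurrence. They are therefore periodic from some $n_0$ on, say with period $h_0$. If $h$ is a positive multiple of $h_0$, then $\beta_h=\beta S^{n_0}(S^h-I)$ is a nonzero integer vector.

For real $t$ put $z_n=e(\beta S^nx+tn)$. Then $z_{n+h}\overline{z_n}=e(th)\,e(\beta_hS^{n-n_0}x)$ has mean zero. By van der Corput's inequality with shifts in $h_0\mathbb Z$, so does $z_n$. Taking $t\in p^{-1}\mathbb Z$ isolates the progressions modulo $p$.

Weyl's criterion now gives $\mathrm{Eq}(S)\subset\mathrm{Eq}(S^p)$. For the reverse inclusion, apply the first assertion to $S^p$ and the vectors $\beta S^r$, $0\le r<p$. ∎

**Lemma 2.** *If $S\not\sim T$, then $\mathcal C(S,T)$ is a finite union of proper subspaces of $\mathbb Q^d$.*

*Proof.* The subspace $C_{p,q}=\{\alpha:\alpha S^{pn}=\alpha T^{qn}\ \forall n\ge0\}$ is proper, and $C_{p,q}\subset C_{kp,kq}$. So among the $C_{p,q}$ with a given ratio $q/p$, one contains all the others.

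If $0\ne\alpha\in C_{p,q}$, then $S^p$ and $T^q$ agree on $\alpha\,\mathbb Q[T^q]$. Hence $|\mu|^p=|\lambda|^q>1$ for some eigenvalues $\mu$ of $S$ and $\lambda$ of $T$. This leaves finitely many ratios $q/p$. ∎

Given a probability measure $\nu$, a matrix $S\in\mathcal E$, a vector $\beta$ and an integer $N$, call a pair $(m,n)$ with $0\le m,n<N$ *exceptional* if

$$|\hat\nu(\beta S^n-\beta S^m)|>(\log N)^{-2}.$$

The next lemma is a case of the Davenport–Erdős–LeVeque criterion [DEL].

**Lemma 3.** *Suppose that for each nonzero $\beta\in\mathbb Z^d$ there are $O(N^{7/4})$ exceptional pairs. Then $\nu(\mathrm{Eq}(S))=1$.*

*Proof.* The averages $M_N(x)=N^{-1}\sum_{n<N}e(\beta S^nx)$ satisfy $\int|M_N|^2d\nu\ll(\log N)^{-2}$. This is summable along $N_j=\lceil\exp(j^{2/3})\rceil$, so $M_{N_j}\to0$ almost everywhere. Since $N_{j+1}/N_j\to1$, also $M_N\to0$ almost everywhere. ∎

**Lemma 4.** *Suppose that $\alpha T^n\in\mathbb Z^d$ for all $n\ge0$, and that $\|\alpha T^nx\|\ge1/4$ for an infinite set of $n$ with bounded gaps. Then $x\in\mathrm{ND}(T)$.*

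*Proof.* There is an $h$ such that every $n\ge0$ admits $0\le j\le h$ with $\|\alpha T^j\,T^nx\|\ge1/4$. Thus $\operatorname{dist}(T^nx,\mathbb Z^d)\ge(4\max_{j\le h}|\alpha T^j|)^{-1}$. ∎

## 3. A balanced Cantor measure

**Proposition 5.** *Let $\Lambda\ge17d$, $y\in\mathbb R^d$ and $0<\varepsilon\le1$. For each $k\ge1$ let $\xi_k$ be a real row vector, and let $v_{k,1},\dots,v_{k,r_k}$ be real column vectors, where $1\le r_k\le d$. Assume that*

$$|\xi_{k+1}|\ge\Lambda|\xi_k|,\qquad \xi_kv_{k,i}=1,\qquad|\xi_jv_{k,i}|\le\Lambda^{j-k}\ \ (j<k),\qquad|v_{k,i}|\le\varepsilon\Lambda^{-k}.\tag{3.1}$$

*Then there is a probability measure $\nu$ on the ball $B(y,\varepsilon)$ with the following properties.*

**(a)** *For $\nu$-almost every $x$ we have $\|\xi_kx\|\ge1/4$ for all $k$.*

**(b)** *Every Borel set of positive $\nu$-measure has Hausdorff dimension at least $d-c_d/\log\Lambda$, where $c_d$ depends only on $d$.*

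**(c)** *Let $0<\delta<1/2$ and $|\hat\nu(\gamma)|>\delta$. Then $\gamma=\gamma_0+\sum_ka_k\xi_k$ for a vector $\gamma_0$ and integers $a_k$ satisfying*

$$|\gamma_0|+\sum_k|a_k|\ll_{d,\varepsilon}\log^2(1/\delta)$$

*and*

$$\Big|\Big(\gamma_0+\sum_{j\le k}a_j\xi_j\Big)v_{k,i}\Big|\ge\frac\delta2\qquad\text{for all }i,\text{ whenever }a_k\ne0.$$

*Proof.* Put $\operatorname{sinc}u=\sin(\pi u)/(\pi u)$. Recall that $\sum_{a\in\mathbb Z}\operatorname{sinc}^2(u-a)=1$.

*Sharing a constraint.* Let $\tau$ be the threefold convolution of the indicator function of $[-\frac12,\frac12]$. For $s\in\mathbb R$ define a measure $\pi_s$ on $\mathbb R^r$ by

$$\int\phi\,d\pi_s=\sum_{m\in\mathbb Z}\int_{\mathbb R^{r-1}}\phi(t)\prod_{i=1}^r\tau(t_i)\,dt_2\cdots dt_r,\qquad t_1=s+m-t_2-\dots-t_r.$$

For $r=1$ there is no integration. On the support of $\pi_s$ we have $|t_i|\le3/2$ and $\sum t_i\equiv s\pmod1$. Poisson summation, applied to the convolution of the functions $e(u_it)\tau(t)$, gives

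$$\int e\Big(\sum_iu_it_i\Big)d\pi_s(t)=\sum_{a\in\mathbb Z}e(as)\prod_{i=1}^r\operatorname{sinc}^3(u_i-a).\tag{3.2}$$

Taking $u=0$ shows that $\pi_s$ is a probability measure. If even one $u_i$ is zero, only the term $a=0$ survives, and (3.2) does not depend on $s$. This is the balance property.

*Noise.* Fix a random vector $Z\in\mathbb R^d$ with $|Z|\le1/8$ and bounded density, whose Fourier transform $\psi(\eta)=\mathbb E\,e(\eta Z)$ satisfies

$$|\psi(\eta)|\le\exp(-c|\eta|^{1/2})\qquad(|\eta|\ge1/2)\tag{3.3}$$

with $c=c(d)>0$. For example, take independent coordinates distributed as $c'\sum_{m\ge1}m^{-2}U_m$, where the $U_m$ are independent and uniform on $[-\frac12,\frac12]$ and $c'>0$ is small. The Fourier transform of a coordinate is $\prod_m\operatorname{sinc}(c't/m^2)$. Its modulus is less than $1$ for $t\ne0$ and is at most $\pi^{-\lfloor\sqrt{c'|t|}\rfloor}$, which gives (3.3).

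*Construction.* Let $x_0=y+\varepsilon Z_0$, where $Z_0$ is a copy of $Z$. Given $x_{k-1}$, draw $t\in\mathbb R^{r_k}$ from $\pi_s$ with $s=\frac12-\xi_kx_{k-1}$. Draw an independent copy $Z_k$ of $Z$, and set

$$x_k=x_{k-1}+\sum_it_iv_{k,i}+Z_k/|\xi_k|.$$

By (3.1), $1/|\xi_k|\le|v_{k,1}|\le\varepsilon\Lambda^{-k}$. Hence $|x_k-x_{k-1}|\le2d\varepsilon\Lambda^{-k}$. So $x_k$ converges to a point $x\in B(y,\varepsilon)$, and $|x-x_k|\le\Lambda^{-k}$. Let $\nu_k$ and $\nu$ be the laws of $x_k$ and $x$.

*Proof of (a).* The number $\xi_kx_k$ is within $1/8$ of $\frac12+\mathbb Z$. By (3.1),

$$|\xi_k(x-x_k)|\le2d\sum_{l>k}\Lambda^{k-l}\le1/8.$$

*Proof of (b).* Use linear coordinates $z=(z',z'')$ on $\mathbb R^d$ with $z'=\xi_kz$. The law of the $k$th displacement $\Delta_z$, started from $z$, depends only on $z'$. The variable $\xi_k\Delta_z$ lies in $[-2d,2d]$. Because of $Z_k$, it has a density bounded by some $C=C(d)$.

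For $\phi\ge0$ put $\Phi(z')=\int\phi(z',z'')\,dz''$. Then

$$\iint\mathbb E\,\phi(z+\Delta_z)\,dz''dz'=\int\mathbb E\,\Phi(z'+\xi_k\Delta_z)\,dz'\le4dC\iint\phi\,dz''dz'.$$

Thus each step multiplies the supremum of the density by at most $C_1=4dC$, and $\nu_k$ has density $O(C_1^k)$. For $\Lambda^{-k}\le\sigma<\Lambda^{1-k}$ we obtain

$$\nu(B(z,\sigma))\le\nu_k(B(z,2\sigma))\ll C_1^k\sigma^d\ll\sigma^{d-\log C_1/\log\Lambda}.$$

The mass distribution principle gives (b).

*Proof of (c).* Conditioning on $x_{k-1}$ and using (3.2) gives

$$\hat\nu_k(\gamma)=\psi(\gamma/|\xi_k|)\sum_{a\in\mathbb Z}(-1)^a\,\hat\nu_{k-1}(\gamma-a\xi_k)\prod_i\operatorname{sinc}^3(\gamma v_{k,i}-a).$$

The weights $\operatorname{sinc}^2(\gamma v_{k,1}-a)$ sum to $1$. So for some integer $a$,

$$|\hat\nu_k(\gamma)|\le|\psi(\gamma/|\xi_k|)|\;|\hat\nu_{k-1}(\gamma-a\xi_k)|\prod_i|\operatorname{sinc}(\gamma v_{k,i}-a)|.$$

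Choose $n$ with $|\hat\nu_n(\gamma)|>\delta$ and iterate downwards. We get integers $a_k$ and vectors $\gamma_n=\gamma$, $\gamma_{k-1}=\gamma_k-a_k\xi_k$, with

$$\delta<|\psi(\varepsilon\gamma_0)|\prod_{k=1}^n\Big(|\psi(\gamma_k/|\xi_k|)|\prod_i|\operatorname{sinc}(\gamma_kv_{k,i}-a_k)|\Big).\tag{3.4}$$

Every factor is at most $1$, so every factor exceeds $\delta$. For an integer $a\ne0$ we have $|\operatorname{sinc}(u-a)|\le2|u|$. This proves the last assertion of (c).

Put $\kappa_0=\varepsilon|\gamma_0|$ and $\kappa_k=|\gamma_k|/|\xi_k|$. By (3.3) and (3.4),

$$\sum_{\kappa_k\ge1/2}\kappa_k\le\Big(\sum_{\kappa_k\ge1/2}\kappa_k^{1/2}\Big)^2\le c^{-2}\log^2(1/\delta).$$

This bounds $|\gamma_0|$. Also $|a_k|\le\kappa_k+\kappa_{k-1}\le2\max(\kappa_k,\kappa_{k-1})$, so this maximum is at least $1/2$ when $a_k\neq0$. Hence $\sum|a_k|\le4c^{-2}\log^2(1/\delta)$. ∎

## 4. Orbits rarely have short expansions

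### Two arithmetic lemmas

The one deep result we use is the following case of [SS, Theorem 1].

**Theorem (Schlickewei–Schmidt).** *Let $\mathbb K$ be a number field. Let $P_1,\dots,P_h\in\mathbb K[X_1,\dots,X_m]$ be nonzero, of total degree at most $\Delta$, and let $\omega_1,\dots,\omega_h\in(\mathbb K^*)^m$. Write $\omega_l^{\mathbf z}=\prod_j\omega_{lj}^{z_j}$. Suppose that $\omega_1^{\mathbf z}=\dots=\omega_h^{\mathbf z}$ with $\mathbf z\in\mathbb Z^m$ forces $\mathbf z=0$. Then the equation*

$$\sum_lP_l(\mathbf x)\,\omega_l^{\mathbf x}=0$$

*has at most $2^{35B^3}[\mathbb K:\mathbb Q]^{6B^2}$ solutions $\mathbf x\in\mathbb Z^m$ for which no proper nonempty subsum vanishes. Here $B=\max\big(m,h\binom{m+\Delta}{m}\big)$.*

An *exponential polynomial* over $\mathbb K$ is a finite sum $\sum_\mu Q_\mu(n)\mu^n$ with distinct $\mu\in\mathbb K^*$ and nonzero $Q_\mu\in\mathbb K[X]$. The $\mu$ are its *roots*.

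**Lemma 6.** *Let $b,c_1,\dots,c_J$ be exponential polynomials over $\mathbb K$, where $J\ge0$. Assume that:*

* *none of their roots is a root of unity;*
* *no quotient of two distinct roots of $b$ is a root of unity;*
* *some root $\mu_0$ of $b$ is multiplicatively independent of each root of each $c_j$.*

*Then there is a constant $C$ such that, for all $z\in\mathbb K$ and $W\ge2$, at most $\exp(W^C)$ integers $n$ admit a representation*

$$b(n)=z+\sum_{l=1}^s\pm c_{j_l}(k_l),\qquad 0\le s\le W,\quad k_l\in\mathbb Z.$$

*Proof.* Discard the finitely many $n$ at which the coefficient of $\mu_0^n$ vanishes. Expand the equation into $O(W)$ terms, one for each root, and one for $z$ if $z\neq0$. For a given solution, partition these terms into minimal vanishing subsums, and take the subsum containing the $\mu_0$-term. It contains at least one other term.

There are $e^{O(W)}$ choices for $s$, the signs, the $j_l$ and this subsum. Fix one. Regard the subsum as an equation in $n$ and those $k_l$ that occur in it.

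Suppose that all its exponential parts agree at an integer vector $(z_0,(z_l))$. Comparing the $\mu_0$-term with another term gives one of

$$\mu_0^{z_0}=1,\qquad\mu_0^{z_0}=\mu^{z_0},\qquad\mu_0^{z_0}=\lambda^{z_l},$$

where $\mu\ne\mu_0$ is a root of $b$ and $\lambda$ is a root of some $c_j$. In each case $z_0=0$. Each remaining coordinate then satisfies $\lambda^{z_l}=1$ for some such $\lambda$, so $z_l=0$.

The Schlickewei–Schmidt theorem therefore applies. Since the degrees are bounded, $B\le W^{O(1)}$. ∎

The next lemma is a form of Lenstra's gap principle [L]. Let $h(\lambda)$ denote the absolute logarithmic height. It is positive when $\lambda\neq0$ is not a root of unity.

**Lemma 7.** *Let $\lambda\in\mathbb K^*$. Let $c_j\in\mathbb K$ be algebraic integers with $\sum_j|\sigma(c_j)|\le H$ for every complex embedding $\sigma$. Suppose that $\sum_jc_j\lambda^{l_j}=0$ with $l_j\in\mathbb Z$, and that no $l_j$ lies strictly between the integers $b$ and $b+g$, where $g\ge1$. If $g\,h(\lambda)>\log H$, then $\sum_{l_j\le b}c_j\lambda^{l_j}=0$.*

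*Proof.* We may assume $b=0$. Put

$$z=\sum_{l_j\le0}c_j\lambda^{l_j}=-\sum_{l_j\ge g}c_j\lambda^{l_j}.$$

At a place $v$, use the first expression if $|\lambda|_v\ge1$ and the second otherwise. This gives $|z|_v\le H_v\min(1,|\lambda|_v)^g$, where $H_v=H$ at archimedean places and $H_v=1$ elsewhere. If $z\ne0$, the product formula yields $1\le He^{-gh(\lambda)}$, a contradiction. ∎

### The frequencies attached to $(T,\alpha)$

Fix $\Lambda\ge17d$, $T\in\mathcal E$ and $0\ne\alpha\in\mathbb Q^d$. Scale $\alpha$ so that $\alpha T^n\in\mathbb Z^d$ for all $n\ge0$. Using (2.1), choose a non-degenerate power $\Theta=T^K$ such that:

* $|\alpha\Theta^{k+1}|\ge\Lambda|\alpha\Theta^k|$ for all $k\ge0$;
* every eigenvalue of $\Theta$ of modulus greater than $1$ has modulus at least $\Lambda$.

Let $V,F,A,\theta$ be as in §2. From each of the $r\le d$ distinct irreducible rational factors of $F$, choose a root $\lambda_i$ with $|\lambda_i|\ge\Lambda$. The map $\alpha P(\Theta)\mapsto P(\lambda_i)$ is well defined and linear on $V$. So there is a complex column vector $w_i$ with

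$$\alpha P(\Theta)w_i=P(\lambda_i)\qquad(P\in\mathbb Q[X]).$$

Define

$$\xi_k=\alpha\Theta^k,\qquad v_{k,i}=\operatorname{Re}(\lambda_i^{-k}w_i).\tag{4.1}$$

Then $\xi_jv_{k,i}=\operatorname{Re}\lambda_i^{j-k}$. So the first three conditions in (3.1) hold, and $|v_{k,i}|\le|w_i|\Lambda^{-k}$.

For large $N$ put

$$W=\lfloor(\log\log N)^3\rfloor,\qquad g=\lceil(\log N)^2\rceil.$$

Note that $\exp(W^C)=N^{o(1)}$ for every fixed $C$.

For $P=\sum a_kX^k\in\mathbb Z[X]$ write $P_{\le k}=\sum_{j\le k}a_jX^j$. Call $P$ *$N$-admissible* if $\deg P\le N^2$, $\sum|a_k|\le W$, and

$$|P_{\le k}(\lambda_i)|\ge|\lambda_i|^k/N\qquad\text{for all }i,\text{ whenever }k\ge g\text{ and }a_k\ne0.\tag{4.2}$$

The zero polynomial is admissible.

**Proposition 8.** *Let $S\in\mathcal E$ satisfy $\alpha\notin\mathcal C(S,T)$, and let $0\ne\beta\in\mathbb Q^d$. There is an $N_0$ such that, for all $N\ge N_0$ and all $\eta\in\mathbb Q^d$, at most $N^{1/2}$ integers $0\le n<N$ satisfy*

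$$\beta S^n=\eta+\alpha P(\Theta)\quad\text{for some $N$-admissible }P.$$

*Proof.* Split $n$ into residue classes modulo a fixed $p$. This replaces $(S,\beta)$ by the pairs $(S^p,\beta S^j)$, $0\le j<p$, and does not change $\mathcal C(S,T)$. Taking $p$ sufficiently divisible, it suffices to prove the bound $N^{1/3}$ under two extra assumptions:

* $S$ is non-degenerate;
* if an eigenvalue $\mu$ of $S$ and a root $\lambda$ of $F$ are multiplicatively dependent, then $\mu=\lambda^\rho$ for a nonzero integer $\rho$.

Put $u_n=\beta S^n$, and suppose that the bound fails. Then for arbitrarily large $N$ there are a vector $\eta$ and a set $E\subset[0,N)$ of more than $N^{1/3}$ integers with

$$u_n=\eta+\alpha P_n(\Theta),\qquad P_n\text{ being $N$-admissible}\qquad(n\in E).\tag{4.3}$$

We show that $\alpha\in\mathcal C(S,T)$. Let $\mathbb K$ be a number field containing the eigenvalues of $S$ and $T$. Implied constants below do not depend on $N$ or $\eta$.

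**Step 1: the shape of $u_n$.** Let $w$ be a rational column vector annihilating $V$. By (4.3), the exponential polynomial $u_nw$ is constant on $E$. By Lemma 6 with $J=0$, it vanishes identically. Hence $u_n\in V$ for all $n\ge0$, and so $\eta\in V$. From now on we regard these vectors as elements of $A$.

Write

$$A_{\mathbb K}=A\otimes\mathbb K=\prod_\lambda A_\lambda,\qquad A_\lambda=\mathbb K[X]/(X-\lambda)^{e_\lambda}.$$

In $A_\lambda$ the element $\theta/\lambda$ is unipotent, so $(\theta/\lambda)^k$ is a polynomial in $k\in\mathbb Z$. If $\ell$ is a linear coordinate on $A_\lambda$, then $\ell(\theta^k)$ is therefore $\lambda^k$ times a polynomial in $k$.

Apply $\ell$ to (4.3), writing $P_n$ as a sum of at most $W$ terms $\pm X^k$. By Lemma 6, every root of $\ell(u_n)$ is multiplicatively dependent on $\lambda$. So every such root has the form $\lambda^\rho$ with $\rho\in\mathbb Z\setminus\{0\}$.

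In $A_\lambda$, the scalar $\lambda^{\rho n}$ equals $\theta^{\rho n}$ times a polynomial in $n$. Collecting the components, we obtain

$$u_n=\sum_{\rho\in\mathcal R}q_\rho(n)\,\theta^{\rho n}\qquad(n\ge0).\tag{4.4}$$

Here $\mathcal R\subset\mathbb Z\setminus\{0\}$ is finite and nonempty, and the $q_\rho$ are nonzero polynomials with coefficients in $A_{\mathbb K}$. Fix this representation. It does not depend on $N$.

**Step 2: each $\rho$ is positive, and each $q_\rho$ is a constant unit of $A$.** Fix $n_0\in E$. For $n\in E$ we have

$$\sum_\rho q_\rho(n)\theta^{\rho n}-P_n(\theta)-\sum_\rho q_\rho(n_0)\theta^{\rho n_0}+P_{n_0}(\theta)=0.\tag{4.5}$$

For large $N$ this is a sum of at most $3W$ terms $c\,\theta^l$ with $|l|\le N^2$. Order the exponents $l$, and cut wherever two consecutive ones differ by at least $g$. The resulting *clusters* have diameter at most $D=3Wg$.

The terms of each cluster sum to zero. To see this, apply a coordinate $\ell$ of $A_\lambda$. Each term becomes $c'\lambda^l$, where $c'$ is the value of one of finitely many fixed polynomials over $\mathbb K$ at integers of size at most $N^2$. After clearing a fixed denominator, Lemma 7 applies at every cut, because $H=N^{O(1)}$ and $g\ge(\log N)^2$.

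Remove from $E$ all $n$ for which one of the following holds:

* $n\le2D$;
* some $q_\rho(n)$ is zero;
* some $\rho n$, $\rho\in\mathcal R$, is within $D$ of an exponent of $P_{n_0}$ or of a number $\rho'n_0$, $\rho'\in\mathcal R$.

This removes $O(WD)$ elements. So the remaining set $E'$ has at least $N^{1/3}/2$ elements.

Let $n\in E'$ and $\rho\in\mathcal R$. The cluster of $q_\rho(n)\theta^{\rho n}$ in (4.5) contains no other terms except terms of $P_n$. Thus

$$q_\rho(n)\theta^{\rho n}=P^*(\theta),$$

where $P^*$ is the part of $P_n$ in that cluster. Since $q_\rho(n)\neq0$, we have $P^*\ne0$.

Let $k=\deg P^*$. Since $k\ge0$, $|k-\rho n|\le D$ and $n>2D$, we get $\rho>0$ and $k>D\ge g$. The exponents of $P_n$ below the cluster are at most $k-g$. So (4.2) gives, for every $i$,

$$|P^*(\lambda_i)|\ge|\lambda_i|^k\,(N^{-1}-W\Lambda^{-g})>0.$$

Therefore $P^*$ is coprime to $F$, and $q_\rho(n)=\theta^{-\rho n}P^*(\theta)$ is a unit of $A$.

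Moreover, $q_\rho(n)$ is a sum of at most $W$ terms $\pm\theta^l$ with $|l|\le D$. So $q_\rho$ takes at most $(4D+3)^W=N^{o(1)}$ values on $E'$. A fixed nonconstant polynomial takes each value $O(1)$ times. Hence $q_\rho$ is constant.

**Step 3: a dimension count.** Let $U\subset V$ be the span of the $u_n$, $n\ge0$. Let $G$ be the monic polynomial of least degree with $\beta G(S)=0$. Then $\deg G=\dim U\le\dim V=\deg F$. By (4.4),

$$0=\beta G(S)S^n=\sum_{\rho\in\mathcal R}q_\rho\,G(\theta^\rho)\,\theta^{\rho n}\qquad(n\ge0).$$

For $\rho\ne\rho'$ the element $\theta^\rho-\theta^{\rho'}$ is a unit, since no root of $F$ is zero or a root of unity. So the Vandermonde matrix of the $\theta^\rho$ is invertible over $A$. As the $q_\rho$ are units, $G(\theta^\rho)=0$ for every $\rho\in\mathcal R$.

By (2.2) and the degree bound, $G=F_\rho$ for every $\rho\in\mathcal R$, and $U=V$. The largest modulus of a root of $F_\rho$ increases strictly with $\rho$. So $\mathcal R$ has a single element $\rho$.

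Thus $u_nS=u_{n+1}=u_n\Theta^\rho$ for all $n$. The $u_n$ span $V$, so $S=\Theta^\rho$ on $V$. Since $V$ is $\Theta$-invariant and contains $\alpha$, we get $\alpha S^n=\alpha T^{K\rho n}$ for all $n\ge0$. This contradicts $\alpha\notin\mathcal C(S,T)$. ∎

## 5. Proofs of the theorems

To prove that a Borel set is thick, we fix an arbitrary ball $B(y,\varepsilon)$ with $\varepsilon\le1$ and an arbitrary $\Lambda\ge17d$. We then find a measure $\nu$ from Proposition 5 that gives the set full measure. Letting $\Lambda\to\infty$ in Proposition 5(b) gives thickness. Since $\mathcal E$ is countable, normality can be checked for one $S$ at a time.

We always apply Proposition 5(c) to $\gamma=\beta S^n-\beta S^m$, where $(m,n)$ is exceptional and $\delta=(\log N)^{-2}$. For large $N$ it gives

$$\gamma=\gamma_0+\sum a_k\xi_k,\qquad|\gamma_0|+\sum|a_k|\le W.\tag{5.1}$$

Note that $|\gamma|\le e^{O(N)}$. The $\xi_k$ will be integer vectors, so $\gamma_0\in M^{-1}\mathbb Z^d$, where $M$ is a common denominator of the powers of $S$.

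### Proof of Theorem B(1)

Let $x\in\mathrm{Eq}(\mathcal S)$, and let $\Theta$ be a non-degenerate power of $T$. Take any nonzero $\alpha\in\mathbb Z^d$. Since $T$ is not free from $\mathcal S$, there are $S\in\mathcal S$ and $p,q\ge1$ with $\alpha S^{pn}=\alpha\Theta^{qn}$ for all $n\geq0$.

Thus $S^p=\Theta^q$ on $\alpha\,\mathbb Q[\Theta^q]$, which equals $\alpha\,\mathbb Q[\Theta]$ by (2.2). Hence

$$\alpha\Theta^{j+qn}=(\alpha\Theta^j)S^{pn}\qquad(0\le j<q).$$

By Lemma 1, $e(\alpha\Theta^kx)$ has mean zero on each residue class of $k$ modulo $q$. As $\alpha$ was arbitrary, $x\in\mathrm{Eq}(\Theta)=\mathrm{Eq}(T)$. ∎

### Proof of Theorem B(2)

Choose $\alpha\neq0$ outside every $\mathcal C(S,T)$, $S\in\mathcal S$. Take the data (4.1) for $k\ge L$. If $L$ is large, then (3.1) holds after renumbering, and Proposition 5 gives a measure $\nu$. We keep the indices of (4.1). By Proposition 5(a) and Lemma 4, $\nu(\mathrm{ND}(T))=1$.

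Fix $S\in\mathcal S$ and $0\ne\beta\in\mathbb Z^d$. Let $N$ be large and let $(m,n)$ be exceptional. Then (5.1) reads $\gamma=\gamma'+\alpha P(\Theta)$, with $\gamma'=\gamma_0$ and $P=\sum a_kX^k$.

If $P\ne0$, Proposition 5(c) at $k=\deg P$ gives $\delta/2\le|\gamma|\,|w_1|\,\Lambda^{-\deg P}$. So $\deg P=O(N)$. In particular,

$$\deg P\le N^2,\qquad|\gamma'|\le(\log N)^2,\qquad|w_i|\le2\log N.\tag{5.2}$$

If $k\ge g$ and $a_k\ne0$, then Proposition 5(c) and (5.2) give

$$|\lambda_i^{-k}P_{\le k}(\lambda_i)|\ge|\alpha P_{\le k}(\Theta)v_{k,i}|\ge\frac\delta2-|\gamma'v_{k,i}|\ge\frac\delta2-2(\log N)^3\Lambda^{-g}\ge\frac1N.\tag{5.3}$$

Hence $P$ is $N$-admissible.

There are $N$ choices of $m$ and $O((\log N)^{2d})$ choices of $\gamma'\in M^{-1}\mathbb Z^d$. For each, Proposition 8 with $\eta=\beta S^m+\gamma'$ leaves at most $N^{1/2}$ values of $n$. So there are $O(N^{7/4})$ exceptional pairs, and Lemma 3 gives $\nu(\mathrm{Eq}(S))=1$. ∎

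### Proof of Theorem A

If $S\not\sim T$, then $T$ is free from $\{S\}$ by Lemma 2, because $\mathbb Q^d$ is not a finite union of proper subspaces. So (1) implies (3), by Theorem B(2). Clearly (3) implies (2), and (2) implies (1) by Lemma 1. ∎

### Proof of Theorem B(3)

Lebesgue-almost every point is $S$-normal: apply Lemma 3 to normalized Lebesgue measure on any coordinate cube of side $M$. This settles the case in which no matrix is free from $\mathcal S$.

Otherwise we alternate between the free matrices, as in [BBS]. For each of them fix $\alpha$ and data (4.1) as in the proof of B(2), with the same $\Lambda$. List the free matrices as $T_1,T_2,\dots$, each occurring infinitely often, and denote their data by $\alpha_j,\Theta_j,w^{(j)}_i$. Also list the pairs $(S,\beta)\in\mathcal S\times(\mathbb Z^d\setminus\{0\})$.

*Block $j$* consists of the data (4.1) for $T_j$ with $L_j\le k<2L_j$. Choose $3\le L_1<L_2<\cdots$ successively, so large that:

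1. the concatenation of blocks $1,\dots,j$ satisfies (3.1);
2. $\log L_j$ exceeds every $|w_i^{(j)}|$ and the norm of every frequency in the earlier blocks;
3. $L_j^{1/2}$ exceeds the threshold $N_0$ of Proposition 8 for $(T_j,\alpha_j)$ and each of the first $j$ pairs $(S,\beta)$.

To see that the first requirement can be met, suppose the earlier blocks have $b$ terms in all. A vector $v$ of block $j$ at position $\kappa$ in the concatenation satisfies

$$|v|\le\big(|w^{(j)}_i|\Lambda^{b+1-L_j}\big)\Lambda^{-\kappa}.$$

The factor in parentheses tends to $0$ as $L_j\to\infty$, while the norm of the first frequency of block $j$ tends to infinity. The earlier frequencies are fixed, so (3.1) holds for large $L_j$.

Let $\nu$ be the measure given by Proposition 5 for the concatenation of all the blocks.

*Non-normality.* Let $T$ be free, with data $\alpha,\Theta$. For $\nu$-almost every $x$ and infinitely many $j$, we have $\|\alpha\Theta^kx\|\ge1/4$ throughout $L_j\le k<2L_j$. So $(\alpha\Theta^kx)$ is not uniformly distributed modulo $1$. Hence $x\notin\mathrm{Eq}(\Theta)=\mathrm{Eq}(T)$.

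*Normality.* Fix a pair $(S,\beta)$. For large $N$, let $j$ be the largest index with $2L_j\le N^2$. Then $j\to\infty$ as $N\to\infty$. By the third requirement, Proposition 8 applies to $(T_j,\alpha_j)$, $(S,\beta)$ and $N$, once $N$ is large.

Let $(m,n)$ be exceptional, and consider (5.1). Every vector $v$ in a block $j'>j$ satisfies

$$|v|\le(\log L_{j'})\Lambda^{-L_{j'}}\le e^{-N^2/2}.$$

At the last nonzero coefficient in (5.1), Proposition 5(c) gives $|\gamma v|\ge\delta/2$. Since $|\gamma|\le e^{O(N)}$, no block after the $j$th contributes.

Absorb $\gamma_0$ and the contributions of the earlier blocks into a vector $\gamma'\in M^{-1}\mathbb Z^d$. Then

$$\gamma=\gamma'+\alpha_jP(\Theta_j),\qquad\deg P<2L_j,\qquad|\gamma'|\le W\log L_j.$$

As $\log L_j\le2\log N$, the bounds (5.2) hold for large $N$, uniformly in $j$. Hence (5.3) holds, and $P$ is $N$-admissible. The count in the proof of B(2) again gives $O(N^{7/4})$ exceptional pairs. So $\nu(\mathrm{Eq}(S))=1$. ∎

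### Proof of Theorem C

Choose $\alpha\ne0$ with $\alpha T_j^n\in\mathbb Z^d$ for all $j$ and all $n\ge0$. Let $H\ge2$ bound the operator norms of the $T_j$, and put $Q=H\Lambda$.

For $k\ge1$ take $j\in\{1,\dots,J\}$ with $j\equiv k\pmod J$. Let $n_k$ be the least $n\geq 0$ with $|\alpha T_j^n|\ge Q^k|\alpha|$. Put

$$\xi_k=\alpha T_j^{n_k},\qquad r_k=1,\qquad v_{k,1}=\xi_k^{\mathsf t}/|\xi_k|^2.$$

Then $Q^k|\alpha|\le|\xi_k|<HQ^k|\alpha|$. So (3.1) holds after we discard finitely many terms and renumber. Let $\nu$ be the resulting measure. By (2.1) the differences $n_{k+J}-n_k$ are bounded. Thus Proposition 5(a) and Lemma 4 give $\nu(\mathrm{ND}(T_j))=1$ for every $j$.

Let $S\in\mathcal S$ and $0\ne\beta\in\mathbb Z^d$. Choose an eigenvalue $\mu$ of $S$, and an algebraic column vector $w$ in its generalized eigenspace $Y$, such that $\beta w\ne0$. The exponential polynomial $b(n)=\beta S^nw$ has the single root $\mu$. Put $c_j(k)=\alpha T_j^kw$.

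Every root $\lambda$ of $c_j$ is multiplicatively independent of $\mu$. Under the second alternative in the definition of independence, this is immediate. Under the first, $T_j$ preserves $Y$, and $\lambda$ is an eigenvalue of $T_j|_Y$. Then $\mu^p\lambda^q$ is an eigenvalue of $S^pT_j^q$, so it differs from $1$ when $(p,q)\ne0$.

For an exceptional pair $(m,n)$, multiply (5.1) by $w$. This gives

$$b(n)=b(m)+\gamma_0w+\sum_{l=1}^s\pm c_{j_l}(k_l),\qquad s\le W.$$

There are $O(NW^d)$ choices of $(m,\gamma_0)$. By Lemma 6, each leaves $N^{o(1)}$ values of $n$. Lemma 3 gives $\nu(\mathrm{Eq}(S))=1$. ∎
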